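\documentclass{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\Y}{\mathbb{Y}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\card}{\operatorname{card}}
\newcommand{\negl}{O(R^{-\infty})}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\allowdisplaybreaks
\begin{document}
\title{Irregularities of distribution and smoothness of convex bodies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how evenly $N$ points in $\T^2$ can be distributed with respect to all convex bodies whose boundaries obey a given bound in $\mathcal C^\alpha$, $\alpha\ge2$. The least possible discrepancy is
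\[
N^{\frac{\alpha}{4\alpha-2}+o(1)} .
\]
The exponent decreases from Schmidt's $1/3$ towards Beck's $1/4$, and never reaches it. In $\T^3$ the exponent is $\alpha/(3\alpha-2)$. The lower bounds hold for arbitrary real weights and use only bodies of positive curvature. They come from an $L^1$ inequality for the wave equation. The upper bounds hold regardless of curvature, and are attained by a patchwork of random lattices.
\end{abstract}
\maketitle

\section{Introduction}

Let $\mathcal P_N$ be a set of $N$ points in $\T^d=\R^d/\Z^d$, $d\ge2$. Its discrepancy with respect to a bounded set $C\subset\R^d$ is
\[
D(\mathcal P_N,C)=\card\big((\mathcal P_N+\Z^d)\cap C\big)-N|C| .
\]
Since K. Roth's paper \cite{Ro}, the basic problem in irregularities of distribution has been to find, for a given family $\mathcal F$ of sets, the order of growth of
\[
D_N(\mathcal F)=\inf_{\mathcal P_N}\ \sup_{C\in\mathcal F}|D(\mathcal P_N,C)| .
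\]
For convex bodies there are two classical answers. The first is due to W. Schmidt \cite{Sch}.

\begin{theorem}\label{schmidt}
If $\mathcal F$ consists of all convex subsets of the unit cube, then
\[
D_N(\mathcal F)\ge c\,N^{\frac{d-1}{d+1}} .
\]
\end{theorem}

W. Stute \cite{St} for $d\ge3$ and J. Beck \cite{Be2} for $d=2$ showed that this is sharp up to logarithms. The second answer is due to Beck (see \cite{Be1}, \cite{BC}, and H. Montgomery \cite{Mo} for an independent proof of the planar lower bound).

\begin{theorem}\label{beck}
If $\mathcal F$ consists of the rotated, contracted and translated copies of one convex body of diameter less than $1$, then
\[
c_1N^{\frac{d-1}{2d}}\le D_N(\mathcal F)\le c_2N^{\frac{d-1}{2d}}\sqrt{\log N}.
\]
\end{theorem}

For the copies of one body, the role of smoothness has been studied in detail. L. Brandolini and G. Travaglini \cite{BT} proved that in the plane rotations are not needed for the lower bound in Theorem \ref{beck} when the boundary is $\mathcal C^2$, and they found a range of sharp exponents for less regular boundaries. See \cite{Ber}, \cite{BBM}, \cite{BCT} for later developments.

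\medskip

In Theorem \ref{beck} the points may be adapted to the body. Suppose instead that we only know how smooth the body is, say that its boundary is bounded in $\mathcal C^\alpha$. This is the natural setting for numerical integration over smooth domains, as in \cite{BCGT}. In the plane the two theorems place the exponent between $1/4$ and $1/3$. Schmidt's proof adds or removes small caps of area about $1/N$. With smooth bumps in place of caps, as in N. Bakhvalov's lower bounds for cubature formulas \cite{Bak}, it gives the exponent $1/(1+\alpha)$. This settles the case $\alpha=2$, and suggests that Beck's exponent $1/4$ might take over at $\alpha=3$. As far as we know, the correct exponent has not been found for any $\alpha>2$.

\medskip

We prove that the exponent is $\alpha/(4\alpha-2)$. For every $\alpha>2$ this is strictly larger than both $1/4$ and $1/(1+\alpha)$, and strictly smaller than $1/3$. For $\mathcal C^3$ boundaries it equals $3/10$. We also solve the problem in dimension three, and we show that in no dimension is Beck's exponent reached with finitely many derivatives.

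\medskip

We write $a\lesssim b$ for $a\le cb$, and $a\approx b$ for $a\lesssim b\lesssim a$. Constants may depend on fixed parameters such as $d$, $\alpha$, $\varepsilon$, but never on the points. We set $e(t)=e^{2\pi it}$.

\section{Main results}

\begin{definition}
Let $\alpha\ge2$, and fix a constant $A$, sufficiently large in terms of $d$ and $\alpha$. We denote by $\K^\alpha$ the family of convex bodies
\[
C=z_C+\{r\Theta:\ \Theta\in S^{d-1},\ 0\le r\le r_C(\Theta)\},\qquad z_C\in\R^d,
\]
such that $A^{-1}\le r_C\le1/4$ and $\|r_C\|_{\mathcal C^\alpha(S^{d-1})}\le A$. We denote by $\K^\alpha_+$ the subfamily of the bodies with $\mathcal C^\infty$ boundary and with all principal curvatures at least $A^{-1}$.
\end{definition}

Our main result follows from Theorems \ref{lower} and \ref{upper} below.

\begin{theorem}\label{main}
Let $\alpha\ge2$ and $\K^\alpha_+\subset\mathcal F\subset\K^\alpha$. Then, as $N\to\infty$,
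\[
D_N(\mathcal F)=N^{\frac{\alpha}{4\alpha-2}+o(1)}\quad\text{if }d=2,
\qquad
D_N(\mathcal F)=N^{\frac{\alpha}{3\alpha-2}+o(1)}\quad\text{if }d=3 .
\]
\end{theorem}

To state the two bounds in every dimension, let
\[
\beta=\frac{(d-1)\alpha}{2(d\alpha-d+1)},\qquad
\gamma=\frac{(d-1)\alpha-\max(d-3,0)}{2(d\alpha-d+1)} .
\]
Then $\beta=\gamma$ for $d=2,3$, and $\gamma>\frac{d-1}{2d}$ for all $d$ and $\alpha$.

\begin{theorem}\label{lower}
Let $d\ge2$, $\alpha\ge2$ and $\varepsilon>0$. There exists $c>0$ such that for all points $u_1,\dots,u_N\in\T^d$ and all real weights $w_1,\dots,w_N$ there is $C\in\K^\alpha_+$ with
\[
\Big|\sum_{j=1}^Nw_j\chi_{C+\Z^d}(u_j)-N|C|\Big|\ge c\,N^{\gamma-\varepsilon}.
\]
\end{theorem}

\begin{theorem}\label{upper}
Let $d\ge2$ and $\alpha\ge\max(2,d-1)$. There exists $c>0$ such that for every $N\ge2$
\[
D_N(\K^\alpha)\le c\,N^{\beta}\log^{d+1}N .
\]
\end{theorem}

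\begin{remark}
The planar exponent has a simple heuristic explanation. A lattice of $N$ points has about $\lambda^2/N$ frequencies of size $\lambda$. Each contributes about $N\lambda^{-3/2}$ to the discrepancy of a curved body. A $\mathcal C^\alpha$ boundary can be moved by a wavelength $1/\lambda$ independently on $\lambda^{1/\alpha}$ arcs. Hence all the contributions can be given the same sign as long as $\lambda^2/N\le\lambda^{1/\alpha}$, and the largest such $\lambda$ gives $N^{\alpha/(4\alpha-2)}$. Theorem \ref{lower} says that no cubature formula escapes this effect.
\end{remark}

Applying Theorem \ref{lower} to a square grid we obtain a statement on lattice points.

\begin{corollary}
Let $d=2$. For every positive integer $r$ there is $C\in\K^\alpha_+$ such that
\[
\big|\card(rC\cap\Z^2)-r^2|C|\big|\ge c\,r^{\frac{\alpha}{2\alpha-1}-\varepsilon}.
\]
\end{corollary}

Thus an estimate of the lattice point error that is uniform over $\mathcal C^3$ ovals cannot have exponent less than $3/5$. This may be compared with M. Huxley's exponent $131/208$ \cite{Hu}.

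\begin{remark}
We do not determine the factor $N^{o(1)}$ in Theorem \ref{main}. For $d\ge4$ we have $\gamma<\beta$, and we do not know the correct exponent when $\alpha>d-1$.
\end{remark}

Choosing signs on different arcs produces the $L^1$ norm of the local discrepancy, so that Parseval's identity is of no help. We replace it with the following inequality, which says that a wave cannot become small in $L^1$ during a whole interval of time. Let $\X$ be the quotient of $\R^2$ by any lattice, with normalized Haar measure. For a trigonometric polynomial $f$ on $\X$ with spectrum in $\{\eta>0\}$ let
\[
U_tf(x,y)=\sum_{(\xi,\eta)}\widehat f(\xi,\eta)\,e\big(\xi x+\eta y+t\xi^2/\eta\big),
\qquad \|f\|_W=\sum_{(\xi,\eta)}|\widehat f(\xi,\eta)| .
\]

\begin{theorem}\label{wave}
For all $\varepsilon,B>0$ there exists $c>0$, independent of $\X$, with the following property. If $R\ge1$ and the spectrum of $f$ lies in $\{1\le\eta\le4,\ |\xi|\le2\eta\}$, then
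\[
\|f\|_1\le c\,R^{\varepsilon}\,\frac1R\int_R^{2R}\|U_tf\|_1\,dt+c\,R^{-B}\|f\|_W .
\]
\end{theorem}

In $L^p$ with $4/3\le p\le2$, such an inequality follows by duality from the local smoothing theorem of L. Guth, H. Wang and R. Zhang \cite{GWZ}. Duality does not reach $p=1$.

\section{Estimates from below for waves}

In this section we prove Theorem \ref{wave}. We may assume that $R$ is large. Fix a large integer $J$ and let
\[
M=R^{1/(2J+1)},\qquad s_j=M^{-j}\quad(0\le j\le J),
\]
so that $s_J^2=M/R$. We write $\negl$ for a quantity which is $O(R^{-k})$ for every $k$. Let $\Y=\X\times(\R/4R\Z)$, again with normalized measure. Its points are $X=(z,t)=(x,y,t)$, and its frequencies are $(\xi,\eta,\tau)$. Functions and subsets on a torus are identified with their periodic lifts.

\subsection{Planks}

For every real $\theta$ we have the identity
\begin{equation}\label{phase}
\xi x+\eta y+\tau t=\eta\,(y+\theta x+\theta^2t)+(\xi-\theta\eta)(x+2\theta t)+(\tau-2\theta\xi+\theta^2\eta)\,t .
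\end{equation}
Accordingly, we define a \emph{plank} and its dual by
\begin{align*}
T(\theta,s)&=\{|y+\theta x+\theta^2t|<M,\ |x+2\theta t|<s^{-1},\ |t|<s^{-2}\},\\
T^*(\theta,s)&=\{|\eta|\le M^{-1},\ |\xi-\theta\eta|\le s,\ |\tau-2\theta\xi+\theta^2\eta|\le s^2\}.
\end{align*}
We use the square function estimate \cite[Theorem 1.1]{GWZ} in the following form.

\begin{theorem}[Guth, Wang, Zhang]\label{gwz}
Let $0<s<1$ and $1/2\le\eta_0\le5$. For $\theta\in s\Z\cap[-4,4]$ let $g_\theta$ have spectrum in
\[
\{|\eta-\eta_0|\le1/10,\ |\xi-\theta\eta|\le10s,\ |\tau-2\theta\xi+\theta^2\eta|\le10s^2\}.
\]
Then, for every $\varepsilon>0$,
$\ \big\|\sum_\theta g_\theta\big\|_4\le c_\varepsilon s^{-\varepsilon}\big\|\big(\sum_\theta|g_\theta|^2\big)^{1/2}\big\|_4$.
\end{theorem}

In \cite{GWZ} this is stated on $\R^3$ for the circular cone. One reduces to that case by splitting the range of $\theta$ into boundedly many intervals and making linear changes of variables. To pass to $\Y$, multiply each $g_\theta$ by $\varphi(X/L)$, where $\widehat\varphi\in \mathcal C_c^\infty$, and let $L\to\infty$.

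The next lemma is a version of the Nikodym maximal estimate of G. Mockenhaupt, A. Seeger and C. Sogge \cite{MSS}. We give a short proof by the Rademacher--Menshov argument.

\begin{lemma}\label{max}
Let $s,L>0$ and $\theta_0<\dots<\theta_q$. Let $\mathcal A_\theta g(X)$ be the mean of $g$ over $X+LT(\theta,s)$, and let $\mathcal Mg=\max_i\mathcal A_{\theta_i}|g|$. Then
\[
\|\mathcal Mg\|_{L^2(\Y)}\lesssim\log(q+2)\,\|g\|_{L^2(\Y)} .
\]
If $Ls^{-2}\ge R$, the same bound holds for $\|\mathcal Mg(\cdot,0)\|_{L^2(\X)}$.
\end{lemma}

\begin{proof}
Let $g\ge0$, and let $\phi\ge\chi_{[-1,1]}$ be even with $\widehat\phi\in\mathcal C_c^\infty$. By \eqref{phase} we may replace $\mathcal A_\theta$ with the operator whose multiplier is
\[
m_\theta=\widehat\phi(LM\eta)\ \widehat\phi\big(Ls^{-1}(\xi-\theta\eta)\big)\ \widehat\phi\big(Ls^{-2}(\tau-2\theta\xi+\theta^2\eta)\big).
\]
The arguments are polynomials in $\theta$ of degree at most two. Hence, at each frequency, $\theta\mapsto m_\theta$ is uniformly bounded and has uniformly bounded variation. Let $\mathcal D_{i,j}=\mathcal A_{\theta_{(i+1)2^j}}-\mathcal A_{\theta_{i2^j}}$. Parseval's identity gives $\sum_i\|\mathcal D_{i,j}g\|_2^2\lesssim\|g\|_2^2$ for every $j$. By binary expansion of the index,
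\[
\mathcal Mg\le|\mathcal A_{\theta_0}g|+\sum_{2^j\le q}\Big(\sum_i|\mathcal D_{i,j}g|^2\Big)^{1/2},
\]
and the first claim follows. If $Ls^{-2}\ge R$, then for each $(\xi,\eta)$ the multiplier of $\mathcal D_{i,j}$ vanishes for all but boundedly many $\tau\in(4R)^{-1}\Z$. Therefore $\|\mathcal D_{i,j}g(\cdot,0)\|_{L^2(\X)}\lesssim\|\mathcal D_{i,j}g\|_{L^2(\Y)}$, and likewise for $\mathcal A_{\theta_0}$.
\end{proof}

We also need to know that a band-limited function is controlled by its values outside any sparse set.

\begin{lemma}\label{sparse}
Let $T=T(\theta,s)$, and let $g$ be a trigonometric polynomial with $|g|\lesssim1$ and with spectrum in a translate of $5T^*(\theta,s)$. Let $k\ge1$, and let $\rho$ be large in terms of $k$. If a set $H\subset\R^3$ satisfies $|H\cap(X+\rho T)|\le\rho^{-1}|T|$, then
\[
|g(X)|^2\le c_k\Big(\frac1{|T|}\int_{(X+\rho T)\setminus H}|g|^2+\rho^{-2k}\Big).
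\]
\end{lemma}

\begin{proof}
After an affine map and a modulation, $X=0$, $T=(-1,1)^3$, and the spectrum lies in $[-5,5]^3$. Let $Z$ maximize $|g(Z)|(1+|Z|)^{-k}$. If $|Z|\ge\rho/2$, then $|g(0)|\lesssim\rho^{-k}$. Otherwise we use that $|g(Z+Z')|\le|g(Z)|(1+|Z'|)^k$ for all $Z'$. Since $\nabla g$ is the convolution of $g$ with a fixed Schwartz function, $|\nabla g|\lesssim|g(Z)|$ on the unit ball around $Z$. Hence $|g|\ge|g(Z)|/2\ge|g(0)|/2$ on a ball around $Z$ whose radius depends only on $k$. At most half of this ball lies in $H$.
\end{proof}

\subsection{Square functions in $L^1$}

Let $f$ be as in Theorem \ref{wave}, with $\|f\|_W\le1$. As in \cite{BD} and \cite{GWZ}, we first work on a short piece of the cone. Namely, until the end of the proof of Proposition \ref{trace} we assume that, for some $\eta_0\in[1/2,5]$,
\begin{equation}\label{band}
|\eta-\eta_0|\le1/M\quad\text{on the spectrum of }f .
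\end{equation}
Let $\vartheta\in\mathcal C_c^\infty(1,2)$ with $\vartheta(3/2)=1$. Extend $\vartheta(t/R)U_tf(z)$ periodically from $0\le t\le4R$, and delete the Fourier coefficients with $|\tau-\xi^2/\eta|>M/R$. The sum of their moduli is $\negl$. We are left with a trigonometric polynomial $v$ on $\Y$ such that $\sum|\widehat v|\lesssim1$ and
\begin{equation}\label{v}
\|v\|_1\lesssim\frac1R\int_R^{2R}\|U_tf\|_1\,dt+\negl .
\end{equation}

Fix $\psi\in\mathcal C_c^\infty(-1,1)$ with $\psi\ge0$ and $\sum_{i\in\Z}\psi(\cdot-i)=1$. Put $\theta_0=0$. A \emph{node} of generation $j$ is a sequence $\nu=(\theta_0,\dots,\theta_j)$ with $\theta_i\in s_i\Z$ and $|\theta_i-\theta_{i-1}|\le3s_{i-1}$. Its \emph{children} are the nodes of generation $j+1$ that extend it. We set $\theta_\nu=\theta_j$, $T_\nu=T(\theta_j,s_j)$ and $T^*_\nu=T^*(\theta_j,s_j)$. At most $7^j$ nodes of generation $j$ share the same $\theta_\nu$. Let $v_\nu$ and $f_\nu$ be obtained from $v$ and $f$ through the multiplier
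\[
\prod_{i=1}^j\psi\Big(\frac{\xi/\eta-\theta_i}{s_i}\Big).
\]
Then $|v_\nu|\lesssim1$, and $v_\nu$ is the sum of the functions attached to the children of $\nu$. For $1\le j\le J$ the spectrum of $v_\nu$ lies in $\eta_0(\theta_\nu,1,\theta_\nu^2)+5T_\nu^*$. Summing over the nodes of generation $j$, we define
\[
S_j=\Big(\sum_\nu|v_\nu|^2\Big)^{1/2},\qquad\text{so that }S_0=|v| .
\]

For a node $\nu'$ of generation $j-1$, consider the planar parallelogram
\[
E_{\nu'}=\{(x,y,0):\ |y+\theta_{\nu'}x|<M,\ |x|<s_j^{-1}\}.
\]
Then $E_{\nu'}\subset4T_\nu$ for every child $\nu$ of $\nu'$. Thanks to \eqref{band}, the children are already orthogonal on this small set. The argument is the familiar one for equally spaced frequencies, see \cite{RdF}.

\begin{lemma}\label{orth}
Let $\rho$ be a fixed positive power of $R$. Summing over the children $\nu$ of $\nu'$, we have
\[
\sum_\nu|v_\nu(X)|^2\lesssim\frac1{|E_{\nu'}|}\int_{\rho E_{\nu'}}|v_{\nu'}(X+Z)|^2\,dZ+\negl ,
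\]
where $dZ$ and $|E_{\nu'}|$ refer to planar measure.
\end{lemma}

\begin{proof}
Use coordinates $Z$ in which $E_{\nu'}=(-1,1)^2$. Up to a translation, the dual coordinates are $\zeta_1=(\xi-\theta_{\nu'}\eta)/s_j$ and $\zeta_2=M(\eta-\eta_0)$. Write $\theta_\nu=\theta_{\nu'}+hs_j$. The numbers $h$ are $1$-separated, $|h|\le3M$, and
\[
\frac{\xi/\eta-\theta_\nu}{s_j}=\frac{\zeta_1-h\eta_0-h\zeta_2/M}{\eta_0+\zeta_2/M}.
\]
On the spectrum of $v$ we have $|\zeta_2|\le1$. So $v_\nu$ is obtained from $v_{\nu'}$ through a multiplier $m_h(\zeta_1-h\eta_0,\zeta_2)$, where the $m_h$ form a bounded subset of $\mathcal C_c^\infty$. Let $K_h$ be the corresponding kernels. For every integer $k\ge0$, the functions $K_h(Z)(1+|Z|^2)^k$ are bounded in $L^2$, and their spectra have bounded overlap. Bessel's inequality gives
\[
\sum_\nu|v_\nu(X)|^2\lesssim\int_{\R^2}|v_{\nu'}(X+Z)|^2(1+|Z|^2)^{-2k}\,dZ,
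\]
and the lemma follows.
\end{proof}

The following is the main step. We discard the planks on which $S_j$ is too large. Lemma \ref{orth} guarantees that the $L^2$ mass is not discarded with them.

\begin{proposition}\label{step}
Let $\rho=M^{1/(51J)}$, $B>0$ and $1\le j\le J$. Then
\[
\|S_j\|_1\lesssim\rho^{51}\|S_{j-1}\|_1+R^{-B}.
\]
\end{proposition}

\begin{proof}
Here $\nu$ and $\nu'$ range over generations $j$ and $j-1$. Let $S=S_j$ and $m=\|S\|_1$. We may assume that $m\ge R^{-B}$. Since $S\lesssim R$, there is $a\ge m/2$ such that $\Omega=\{a\le S<2a\}$ satisfies $a|\Omega|\ge m/\rho$. These lower bounds for $a$ and $m$ allow us to absorb all terms $\negl$ in \eqref{L2} and \eqref{L4} below.

Let $\mathcal A_\nu$ be the mean over translates of $\rho^3T_\nu$, let $\mathcal M=\max_\nu\mathcal A_\nu$, and let
\[
H=\{S>\rho^{24}a\},\qquad G=\{X\in\Omega:\ \mathcal M\chi_H(X)\le\rho^{-10}\}.
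\]
We have $|H|\le\rho^{-23}|\Omega|$. Lemma \ref{max} gives $|\Omega\setminus G|\le\rho^{21}|H|$, so $|G|\ge|\Omega|/2$. Define
\[
V=\Big(\sum_{\nu'}|v_{\nu'}|^2\chi_{G+\rho E_{\nu'}}\Big)^{1/2}\le S_{j-1}.
\]
Integrating Lemma \ref{orth} over $G$ and summing over $\nu'$, we obtain
\begin{equation}\label{L2}
\|V\|_2^2\gtrsim\rho^{-2}\int_GS^2\gtrsim\rho^{-3}am .
\end{equation}

We now bound $\|V\|_4$. Let $\varphi_\nu$ be a fixed Schwartz function rescaled to $T_\nu$, with integral $1$ and spectrum in $T_\nu^*$. Put
\[
g_\nu=v_\nu\cdot\big(\chi_{G+\rho^2T_\nu}*\varphi_\nu\big).
\]
If $\nu$ is a child of $\nu'$, then $g_\nu=v_\nu+\negl$ on $G+\rho E_{\nu'}$, because $E_{\nu'}\subset4T_\nu$. So on this set $v_{\nu'}$ is the sum of the $g_\nu$ over its children, up to $\negl$. Give an independent random sign to each $\nu'$ and apply Theorem \ref{gwz}, grouping the nodes with the same $\theta_\nu$. This yields
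\begin{equation}\label{sq}
\|V\|_4^4\lesssim\rho\,\Big\|\sum_\nu|g_\nu|^2\Big\|_2^2+\negl .
\end{equation}
Outside $G+2\rho^2T_\nu$ we have $g_\nu=\negl$. If $X\in G+2\rho^2T_\nu$, then $X+\rho T_\nu\subset X_0+\rho^3T_\nu$ for some $X_0\in G$. Hence $|H\cap(X+\rho T_\nu)|\le\rho^{-1}|T_\nu|$, and Lemma \ref{sparse} applies at $X$. Therefore, everywhere,
\[
|g_\nu|^2\lesssim\rho^9\mathcal A_\nu\big(|v_\nu|^2\chi_{H^c}\big)+\negl .
\]
The operators $\mathcal A_\nu$ are self-adjoint, so Lemma \ref{max} and duality give
\[
\Big\|\sum_\nu\mathcal A_\nu F_\nu\Big\|_2\lesssim\log R\ \Big\|\sum_\nu F_\nu\Big\|_2\qquad(F_\nu\ge0).
\]
Then \eqref{sq} implies
\begin{equation}\label{L4}
\|V\|_4^4\lesssim\rho^{20}\int_{H^c}S^4+\negl\lesssim\rho^{92}a^3m .
\end{equation}
By H\"older's inequality, \eqref{L2} and \eqref{L4},
\[
\|S_{j-1}\|_1\ge\|V\|_1\ge\|V\|_2^3\,\|V\|_4^{-2}\gtrsim\rho^{-51}m. \qedhere
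\]
\end{proof}

The planks of the last generation are long enough to bring us back to time zero. We use a distributional inequality in the manner of \cite{BG}.

\begin{proposition}\label{trace}
For every $B>0$ we have $\|f\|_1\lesssim M^{21}\|S_J\|_1+R^{-B}$.
\end{proposition}

\begin{proof}
Let $\nu$ range over generation $J$, let $S=S_J$, and let $T^0_\nu\subset\R^2$ be the section of $T_\nu$ at $t=0$. For $t=3R/2$ we have $U_tf_\nu=v_\nu(\cdot,t)+\negl$. Moreover $f_\nu(z)=\int K(z')U_tf_\nu(z+z')\,dz'$, where
\[
K(x,y)=\int_{\R^2}e\big(-\xi x-\eta y-t\xi^2/\eta\big)\ \omega\Big(\frac{\xi-\theta_\nu\eta}{s_J},M(\eta-\eta_0)\Big)\,d\xi\,d\eta
\]
and $\omega\in\mathcal C_c^\infty$ equals $1$ on $[-4,4]^2$. Clearly $|K|\lesssim|T^0_\nu|^{-1}$. Write the phase as in \eqref{phase}, with $\tau=\xi^2/\eta$. The last term is $t(\xi-\theta_\nu\eta)^2/\eta$, and all its derivatives with respect to the two arguments of $\omega$ are $O(M)$. Integration by parts shows that the integral of $|K|$ over $\{z':(z',t)\notin M^2T_\nu\}$ is $\negl$. Hence
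\begin{equation}\label{back}
|f_\nu(z)|\lesssim M^4\sup_{X\in(z,0)+M^2T_\nu}|v_\nu(X)|+\negl .
\end{equation}

Let now $\mathcal A_\nu$ be the mean over translates of $M^3T_\nu$, and $\mathcal M=\max_\nu\mathcal A_\nu$. For $R^{-B}\le a\le1$ let
\[
H=\{S>a\},\qquad G=\{z\in\X:\ \mathcal M\chi_H(z,0)\le M^{-10}\}.
\]
By the second part of Lemma \ref{max}, $|\X\setminus G|\lesssim M^{21}|H|$. If $z\in G+2MT_\nu^0$, then Lemma \ref{sparse} with $\rho=M$ applies at every point $X$ in \eqref{back}. For these $z$ we get
\[
|f_\nu(z)|^2\lesssim M^{17}\mathcal A_\nu\big(|v_\nu|^2\chi_{H^c}\big)(z,0)+\negl .
\]
Let $\varphi^0_\nu$ be a fixed Schwartz function rescaled to $T_\nu^0$, with integral $1$ and spectrum in $\{|\eta|\le1/M,\ |\xi-\theta_\nu\eta|\le s_J\}$. Let
\[
g=\sum_\nu f_\nu\cdot\big(\chi_{G+MT_\nu^0}*\varphi_\nu^0\big).
\]
Then $g=f+\negl$ on $G$. Each summand is $\negl$ outside $G+2MT^0_\nu$, and the spectra of the summands have bounded overlap. Since $M^3T_\nu$ is longer than the time period, $\int_\X\mathcal A_\nu F(z,0)\,dz\lesssim\int_\Y F$ for $F\ge0$. Thus $\|g\|_2^2\lesssim M^{17}\int_{H^c}S^2+\negl$, and Chebyshev's inequality gives
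\[
|\{|f|>2a\}|\lesssim M^{21}\Big(|\{S>a\}|+a^{-2}\int_{\{S\le a\}}S^2\Big)+\negl .
\]
Since $|f|\le1$, it remains to integrate over $R^{-B}\le a\le1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{wave}]
Let $\|f\|_W\le1$. If \eqref{band} holds, Propositions \ref{step} and \ref{trace} give $\|f\|_1\lesssim M^{22}(\|v\|_1+R^{-B})$. In general we split $f$ into $O(M)$ pieces through the multipliers $\psi(M\eta-i)$, $i\in\Z$. These commute with $U_t$ and are uniformly bounded on $L^1$. By \eqref{v},
\[
\|f\|_1\lesssim M^{23}\Big(\frac1R\int_R^{2R}\|U_tf\|_1\,dt+R^{-B}\Big).
\]
Since $J$ and $B$ are arbitrary, the theorem follows.
\end{proof}

\section{Proofs of the main results}

From now on $n=d-1$.

\subsection{The lower bound}

Let $\alpha>2$. We regard $\sigma=\sum_jw_j\delta_{u_j}-N\,dz$ as a periodic measure on $\R^d$, and we put
\[
D=\sup_{C\in\K_+^\alpha}|\sigma(C)| .
\]
If $C$ is a ball of radius between $1/8$ and $1/4$, the Fourier coefficients of $z\mapsto\sigma(C+z)$ have modulus $|\widehat\sigma(m)\widehat\chi_C(m)|\le D$. By the asymptotics of Bessel functions, a suitable radius gives the crude bound
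\begin{equation}\label{crude}
|\widehat\sigma(m)|\lesssim(1+|m|)^{(d+1)/2}D\qquad(m\in\Z^d).
\end{equation}

We split the nonzero frequencies into sectors. Take a smooth partition of unity by $2d$ functions $\omega$, homogeneous of degree zero, each supported in a cone which after a signed permutation of the coordinates is $\{(\xi,\eta)\in\R^n\times\R:|\xi|_\infty\le2\eta\}$. For $\mu=\frac12,1,2,4,\dots$ let $\ell=\mu^{-1/\alpha}$, and for $q\in\ell\Z^n$ consider the multiplier
\begin{equation}\label{mult}
\omega(\xi,\eta)\ \psi\Big(\log_2\frac{\eta}{2\mu}\Big)\prod_{i=1}^n\psi\Big(\frac{\xi_i/\eta+q_i}{\ell}\Big).
\end{equation}
It is supported in a sector $\Sigma$ of aperture $O(\ell)$ on which $\mu\le\eta\le4\mu$. Let $\mathcal S_\mu$ index the nonzero multipliers \eqref{mult}, for all $\omega$ and $q$, and let $\sigma_\Sigma$ be the corresponding pieces of $\sigma$. Then $\sigma=\widehat\sigma(0)+\sum_\mu\sum_{\Sigma\in\mathcal S_\mu}\sigma_\Sigma$.

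The next proposition says that the bound \eqref{crude} for one frequency essentially holds for the sum over all sectors.

\begin{proposition}\label{sectors}
For every $\varepsilon>0$ and every $\mu$,
\[
\sum_{\Sigma\in\mathcal S_\mu}\|\sigma_\Sigma\|_{L^1(\T^d)}\lesssim\mu^{(d+1)/2+\varepsilon}D .
\]
\end{proposition}

\begin{proof}
By \eqref{crude} we may assume that $\mu$ is large, and by symmetry we may consider one cone. Write $z=(x,y)\in\R^n\times\R$.

\smallskip
\emph{The test bodies.} Fix a large constant $K=K(d)$. For $\kappa\in[K,2K]^n$ let $\phi_\kappa(x)=\sum_i\kappa_ix_i^2$. Let $c_0=20n/K$, and let $g$ be smooth, with $g=0$ on $(-\infty,c_0]$, $g''>0$ on $(c_0,\infty)$, and $g(2c_0)>2c_0$. The bodies
\[
C_\kappa=\{\phi_\kappa(x)+y+g(-y)\le0\}
\]
form a compact family of smooth convex bodies with positive curvature and diameter less than $1/8$. The boundary of $C_\kappa$ contains the graph $y=-\phi_\kappa(x)$, $|x|_\infty\le3/K$.

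Let $b\ge0$ be smooth, supported in $(-\frac12,\frac12)^n$ and equal to $1$ on $[-\frac14,\frac14]^n$. Let $h=1/(8\mu)=\ell^\alpha/8$. Let $x^{(j)}$ be the points of a translate of $\ell\Z^n$ with $|x^{(j)}|_\infty\le2/K$, and let
\[
L_j=\big\{0<y+\phi_\kappa(x)\le h\,b\big((x-x^{(j)})/\ell\big)\big\}.
\]
Any sum of the bumps $h\,b((x-x^{(j)})/\ell)$ has $\mathcal C^\alpha$ norm $O(1)$ and $\mathcal C^2$ norm $O(\ell^{\alpha-2})$. Hence the union of $C_\kappa$ with any of the disjoint sets $L_j$ belongs to $\K^\alpha_+$, and so do its translates. Given $z$, we add first those $L_j$ for which $\sigma(L_j+z)$ is positive, and then those for which it is negative. Comparing with $C_\kappa+z$ we obtain
\begin{equation}\label{flip}
\sum_j|\sigma(L_j+z)|\le4D .
\end{equation}
Now $L_j$ is a translate of
\[
L_{a,\kappa}=\{0<y-a\cdot x+\phi_\kappa(x)\le h\,b(x/\ell)\},\qquad a_i=-2\kappa_ix_i^{(j)} .
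\]
Let $F_{a,\kappa}(z)=\sigma(L_{a,\kappa}+z)$. Averaging \eqref{flip} over $z$ and over the translate of $\ell\Z^n$ gives, for every $\kappa$,
\begin{equation}\label{avg}
\int_{|a|_\infty\le4}\|F_{a,\kappa}\|_1\,da\lesssim\ell^nD .
\end{equation}

\smallskip
\emph{The local discrepancy is a wave.} The Fourier coefficient of $F_{a,\kappa}$ at $(\xi,\eta)$ is $\widehat\sigma(\xi,\eta)$ times
\[
I(\xi,\eta)=\int_{\R^n}e\big((\xi+\eta a)\cdot x-\eta\phi_\kappa(x)\big)\,\frac{e(\eta h\,b(x/\ell))-1}{2\pi i\eta}\,dx .
\]
Let $(\xi,\eta)$ lie in the sector $\Sigma$ with parameter $q$, and let $|a-q|_\infty\le\ell$. In the variable $x/\ell$ the phase is a nondegenerate quadratic polynomial multiplied by $\mu\ell^2=\mu^{1-2/\alpha}$. Its critical point lies in $[-1/K,1/K]^n$, well inside the region where the amplitude is constant. The stationary phase expansion therefore reduces to its first term. For every $k$,
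\[
I(\xi,\eta)=\Gamma_\kappa(\eta)\,e\Big(\sum_{i=1}^n\frac{(\xi_i+\eta a_i)^2}{4\kappa_i\eta}\Big)+O(\mu^{-k}),
\qquad
\Gamma_\kappa(\eta)=\frac{e(\eta h)-1}{2\pi i\eta}\prod_{i=1}^n\frac{e(-1/8)}{\sqrt{2\kappa_i\eta}} .
\]
Let $W_{a,\kappa}$ be the operator whose multiplier is the exponential in this formula. Since $1/8\le\eta h\le1/2$, the quotient of \eqref{mult} by $\mu^{(d+1)/2}\Gamma_\kappa$ stays in a bounded subset of $\mathcal C_c^\infty$, as a function of $(\xi+\eta q)/(\mu\ell)$ and $\eta/\mu$. Hence it is a bounded multiplier on $L^1$. Using \eqref{crude} for the error term, we obtain
\begin{equation}\label{W1}
\|W_{a,\kappa}\sigma_\Sigma\|_1\lesssim\mu^{(d+1)/2}\|F_{a,\kappa}\|_1+\mu^{-k}D .
\end{equation}

The $i$-th factor of $W_{a,\kappa}$ acts only on the variables $(x_i,y)$. After the linear change $\xi'=(\xi_i+\eta a_i)/(\mu\ell)$, $\eta'=\eta/\mu$, it becomes $U_t$ with $t=\mu\ell^2/(4\kappa_i)$, and the spectrum satisfies $1\le\eta'\le4$, $|\xi'|\le2\eta'$. As $\kappa_i$ ranges over $[K,2K]$, the time $t$ ranges over $[R,2R]$, where $R=\mu^{1-2/\alpha}/(8K)$. We apply Theorem \ref{wave} for $i=1,\dots,n$ in turn, each time freezing and then integrating the other variables. By \eqref{crude} the error terms are $O(\mu^{-k}D)$, so
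\begin{equation}\label{W2}
\|\sigma_\Sigma\|_1\lesssim\mu^\varepsilon\int_{[K,2K]^n}\|W_{a,\kappa}\sigma_\Sigma\|_1\,d\kappa+\mu^{-k}D .
\end{equation}
To conclude, insert \eqref{W1} in \eqref{W2}, average over $|a-q|_\infty\le\ell$, sum over $q$, and use \eqref{avg}.
\end{proof}

We now test $\sigma$ on boxes that contain no points, as in Roth's method. The use of rotated long thin boxes of frequencies is taken from \cite{BT}.

\begin{proof}[Proof of Theorem \ref{lower}]
Let $\alpha>2$, and define $\lambda$ and $\Lambda$ by
\[
\Lambda=\lambda^{1-1/\alpha},\qquad\lambda\Lambda^n=2N .
\]
Let $\varphi$ be a fixed smooth bump rescaled to a box with sides $\Lambda^{-1},\dots,\Lambda^{-1},\lambda^{-1}$, supported in this box and with integral $1$. For $O\in SO(d)$ let $\varphi_O$ be its rotation. The box has volume $1/(2N)$, so $\sigma*\varphi_O=-N$ on at least half of $\T^d$. Hence $\|\sigma*\varphi_O\|_1\ge N/2$.

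Let $\Pi_O$ be the dual box dilated by $\lambda^\varepsilon$. It has sides $\lambda^\varepsilon\Lambda,\dots,\lambda^\varepsilon\Lambda,\lambda^{1+\varepsilon}$. Cut $\widehat\varphi_O$ off smoothly to $\Pi_O$. The new kernel has $L^1$ norm $O(1)$. By \eqref{crude} and the rapid decay of $\widehat\varphi_O$, the convolution with $\sigma$ changes by $O(D)$. Therefore
\[
N\lesssim D+\sum_{\mu\lesssim\lambda^{1+\varepsilon}}\ \sum_{\Sigma\in\mathcal S_\mu,\ \Sigma\cap\Pi_O\ne\emptyset}\|\sigma_\Sigma\|_1 .
\]
For these $\mu$ we have $\mu^{-1/\alpha}\lesssim\lambda^\varepsilon\Lambda/\mu$. So a sector $\Sigma\in\mathcal S_\mu$ can meet $\Pi_O$ only if its axis makes an angle $O(\lambda^\varepsilon\Lambda/\mu)$ with the long axis of $\Pi_O$. Averaging over $O$ and applying Proposition \ref{sectors}, we obtain
\[
N\lesssim\lambda^{c\varepsilon}D\,\max_{1\le\mu\le\lambda}\ \mu^{(d+1)/2}\min\big(1,(\Lambda/\mu)^{n}\big),
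\]
where $c$ depends only on $d$. If $d\le3$ the maximum is attained at $\mu=\lambda$, and $D\gtrsim\lambda^{n/2-c\varepsilon}$. If $d\ge4$ it is attained at $\mu=\Lambda$, and $D\gtrsim\lambda^{1-c\varepsilon}\Lambda^{(d-3)/2}$. Since $\lambda=(2N)^{\alpha/(d\alpha-n)}$, in both cases $D\gtrsim N^{\gamma-c\varepsilon}$.

The $\mathcal C^2$ norms and the curvatures of the test bodies have bounds that do not depend on $\alpha$. So the case $\alpha=2$ follows by applying the above argument with an exponent slightly larger than $2$.
\end{proof}

\subsection{The upper bound}

A single lattice is badly distributed with respect to bodies with flat faces. We use a different lattice in each cube of a grid. Diophantine and probabilistic arguments were first combined for convex sets by Beck \cite{Be2}.

Let $p$ be a large prime. For $g\in\{0,\dots,p-1\}^d$, the lattice $\Z^d+\Z g/p$ has dual $\mathcal L_g^*=\{m\in\Z^d:m\cdot g\equiv0\bmod p\}$. A given $m\notin p\Z^d$ belongs to $\mathcal L_g^*$ for a fraction $1/p$ of all $g$. Hence, if $c_d$ is small, for at least half of the $g$ the lattice $\mathcal L_g^*$ has no nonzero vector shorter than $c_dp^{1/d}$. Choose $g$ uniformly among these, so that
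\begin{equation}\label{prob}
\mathbb P(m\in\mathcal L_g^*)\le2/p\qquad(m\notin p\Z^d).
\end{equation}
Let $\mathcal L$ be an independent, uniformly distributed translate of $\Z^d+\Z g/p$. For $F\subset[0,1)^d$ and a unit vector $\Theta$ let
\[
\mathcal E(F)=\card(\mathcal L\cap F)-p|F|,\qquad
\Delta(\Theta)=\sup_{s\in\R}\big|\mathcal E\big(\{z\in[0,1)^d:z\cdot\Theta\le s\}\big)\big| .
\]
Part (c) of the next lemma is essentially contained in \cite{CGT}.

\begin{lemma}\label{lattice}
The following hold.
\begin{enumerate}
\item[(a)] If $F$ is a difference of two convex sets, then $\E\,\mathcal E(F)=0$ and $\E\,\mathcal E(F)^2\lesssim p|F|+1$.
\item[(b)] $\Delta(\Theta)\lesssim p^{1-1/d}$ and $|\Delta(\Theta)-\Delta(\Theta')|\lesssim p\,|\Theta-\Theta'|$.
\item[(c)] $\E\,\Delta(\Theta)\lesssim\log^dp$, uniformly in $\Theta$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The mean vanishes because of the random translation. By Parseval's identity and \eqref{prob},
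\[
\E\,\mathcal E(F)^2\le2p|F|+p^2\sum_{m\in p\Z^d\setminus\{0\}}|\widehat\chi_F(m)|^2 .
\]
The last sum is the mean square error made in computing $|F|$ with a translate of the grid $p^{-1}\Z^d$. It is therefore $O(p^{-2})$.

(b) The product of the covering radius of a lattice and the length of the shortest nonzero dual vector is at most $d/2$, see \cite{Ban}. So the Voronoi cells of $\mathcal L$ have diameter $O(p^{-1/d})$, and this gives the first bound. Inside the unit cube, a half-space with normal $\Theta'$ lies between two half-spaces with normal $\Theta$ whose boundaries are $O(|\Theta-\Theta'|)$ apart. This gives the second bound.

(c) Let $P$ be the intersection of the cube with a half-space with normal $\Theta$. Let $P^\pm$ be obtained by relaxing or tightening each of its $2d+1$ defining inequalities by $1/p$. Let $\varphi\ge0$ be smooth, supported in the open unit ball, with integral $1$. Then $\chi_P$ lies between the convolutions of $\chi_{P^\pm}$ with $p^d\varphi(p\,\cdot)$, and Poisson summation gives
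\[
|\mathcal E(P)|\lesssim1+p\sum_\pm\ \sum_{m\in\mathcal L_g^*\setminus\{0\}}|\widehat\chi_{P^\pm}(m)|\,|\widehat\varphi(m/p)| .
\]
Apply the divergence theorem successively on the faces of $P^\pm$. This bounds $|\widehat\chi_{P^\pm}(m)|$ by a constant times a sum of products $\prod_{j=1}^d(1+|\pi_jm|)^{-1}$, where $\pi_1,\dots,\pi_d$ are the orthogonal projections onto the directions of a flag of faces. Hence
\[
|\widehat\chi_{P^\pm}(m)|\lesssim\Phi(m)=\sum\ \prod_{j=1}^d(1+|m\cdot e_j|)^{-1},
\]
where the sum is over boundedly many orthonormal bases $(e_j)$, which depend only on $\Theta$. We have $\Phi(m)\lesssim|m|^{-1}$, and comparison with an integral gives $\sum_{m\in\Z^d}\Phi(m)|\widehat\varphi(m/p)|\lesssim\log^dp$. We use the first estimate for $m\in p\Z^d$, and the second together with \eqref{prob} for the other $m$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{upper}]
Let $k$ be a large integer and let $p\approx k^{d-2n/\alpha}$ be a prime. Note that $p\gtrsim k$. It is enough to consider
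\[
N=k^dp\approx k^{2d-2n/\alpha},\qquad\text{for which }N^\beta\approx k^n .
\]
Indeed, up to a bounded remainder every integer is the sum of a geometrically decreasing sequence of such numbers, and the discrepancy is additive under disjoint unions of point sets.

Divide $\T^d$ into $k^d$ half-open cubes $Q$ of side $1/k$. Put in each $Q$ an independent rescaled copy of $\mathcal L\cap[0,1)^d$, which has exactly $p$ points, and let $\Delta_Q$ be the corresponding copy of $\Delta$. This defines $\mathcal P_N$. We write $D(F)=D(\mathcal P_N,F)$.

By periodicity we may assume that $z_C\in[0,1]^d$. We use the entropy bound of Kolmogorov and Tikhomirov \cite{KT}: a bounded subset of $\mathcal C^\alpha(S^n)$ can be split into $\exp(O(\delta^{-n/\alpha}))$ sets of diameter at most $\delta$ in the uniform norm. Applied to first derivatives, it also gives a splitting into $\exp(O(\delta^{-n/(\alpha-1)}))$ sets of diameter at most $\delta$ in $\mathcal C^1$. The same bounds hold for $\K^\alpha$ if we also require the points $z_C$ in each class to be within $\delta$ of each other.

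\smallskip
\emph{Step 1: tangent half-spaces.} Let $\mathcal Q(C)$ be the set of the $O(k^n)$ cubes within distance $1/k$ of $\partial C$. For a cube $Q$ near $\partial C$, let $\Theta_Q(C)$ be the outer normal at the point where the ray from $z_C$ through the center of $Q$ meets $\partial C$. We claim that, with probability tending to $1$,
\begin{equation}\label{flat}
\sum_{Q\in\mathcal Q(C)}\Delta_Q(\Theta_Q(C))\lesssim k^n\log^{d+1}k\qquad\text{for all }C\in\K^\alpha .
\end{equation}
Let $w$ be a power of two with $1\le w\lesssim p^{1-1/d}$. Split $\K^\alpha$ into at most $e^{u_w}$ classes, where
\[
u_w\approx(p/w)^{n/(\alpha-1)}+k^{n/\alpha},
\]
of diameter at most $c/k$ in the uniform norm and at most $cw/p$ in $\mathcal C^1$, with $c$ small. Choose a representative $C'$ in each class. Suppose that $C$ is in the class of $C'$, that $Q\in\mathcal Q(C)$, and that $\Delta_Q(\Theta_Q(C))>w$. Then $Q$ is within $2/k$ of $\partial C'$, and $\Delta_Q(\Theta_Q(C'))>w/2$ by Lemma \ref{lattice}(b).

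The number $Z$ of cubes with these last two properties is a sum of independent Bernoulli variables. By Lemma \ref{lattice}(c), $\E Z\lesssim w^{-1}k^n\log^dk$. Since $\E e^Z\le e^{2\E Z}$, we have $Z\le2\E Z+2u_w$ outside an event of probability at most $e^{-2u_w}$. With probability tending to $1$ this holds for all $w$ and all $C'$. Then, by the first bound in Lemma \ref{lattice}(b), the sum in \eqref{flat} is
\[
\lesssim k^n+\sum_w\big(k^n\log^dk+wu_w\big).
\]
It remains to check that $wu_w\lesssim k^n$. Both terms of $wu_w$ are powers of $w$, so it suffices to take $w=1$ and $w=p^{n/d}$. The conditions are
\[
p\lesssim k^{\alpha-1}\qquad\text{and}\qquad p\lesssim k^{d(1-1/\alpha)} .
\]
The first amounts to $(\alpha-2)(\alpha-n)\ge0$, and the second to $2n\ge d$. This proves \eqref{flat}.

\smallskip
\emph{Step 2: from half-spaces to bodies.} We use chaining (see \cite{Du}). Let $\delta_i=2^{-i}k^{-2}$ for $0\le i\le I$, where $I\lesssim\log k$ is the first index with $pk\delta_I\le1$. Then $pk\delta_i\gtrsim1$ for all these $i$. Take successively finer partitions of $\K^\alpha$, the $i$-th having at most $e^{v_i}$ classes of Hausdorff diameter at most $\delta_i$, where $v_i\approx\delta_i^{-n/\alpha}$. Given $C$, let $C_i^-$ be the intersection and $C_i^+$ the convex hull of the bodies in its $i$-th class. The set $C_i^+\setminus C_i^-$ lies within $O(\delta_i)$ of the boundary of any body in that class.

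Let $C'$ be a fixed representative of the class of $C$ at level $0$. Its curvatures are bounded. So for each $Q\in\mathcal Q(C')$ there are half-spaces $H_Q^\pm$ with normal $\Theta_Q(C')$, whose boundaries are $O(k^{-2})$ apart, such that
\[
H_Q^-\cap Q\subset C_0^-\cap Q\subset C_0^+\cap Q\subset H_Q^+\cap Q .
\]
Every other cube is contained in $C_0^-$ or is disjoint from $C_0^+$. Let $C_{-1}^\pm$ be the union of the sets $H_Q^\pm\cap Q$ and of the other cubes contained in $C_0^-$. Whole cubes have zero discrepancy, so \eqref{flat} gives
\begin{equation}\label{start}
|D(C_{-1}^\pm)|\lesssim k^n\log^{d+1}k .
\end{equation}

For $0\le i\le I$ consider the shells $F_i^-=C_i^-\setminus C_{i-1}^-$ and $F_i^+=C_{i-1}^+\setminus C_i^+$. As $C$ varies there are at most $2e^{v_i}$ of them. Each meets $O(k^n)$ cubes, and in each cube it is a difference of two convex sets and has volume $O(k^{-n}\delta_i)$. Thus $D(F_i^\pm)$ is a sum of $O(k^n)$ independent variables of mean zero. Each has variance $O(pk\delta_i)$ by Lemma \ref{lattice}(a). Each is also at least $-cpk\delta_i$, because a number of points is nonnegative.

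Bernstein's inequality for the lower tail states that a sum of independent centered variables, each at least $-b$ and with total variance $V$, is less than $-\sqrt{2Vu}-bu$ with probability at most $e^{-u}$. We take $u=2v_i$ and recall that $pk=Nk^{-n}$. With probability tending to $1$, all the shells satisfy
\[
D(F_i^\pm)\ge-c\big(\sqrt{N\delta_iv_i}+k^{-n}N\delta_iv_i\big)\ge-c\,k^n .
\]
Here we used that $\alpha\ge n$, so that $N\delta_iv_i\lesssim N\delta_0^{1-n/\alpha}\approx k^{2n}$. Trivially, $D(C\setminus C_I^-)$ and $D(C_I^+\setminus C)$ are at least $-cN\delta_I\ge-ck^n$. Finally,
\begin{align*}
D(C)&=D(C_{-1}^-)+\sum_{i=0}^ID(F_i^-)+D(C\setminus C_I^-),\\
D(C)&=D(C_{-1}^+)-\sum_{i=0}^ID(F_i^+)-D(C_I^+\setminus C).
\end{align*}
Together with \eqref{start}, the first identity bounds $D(C)$ from below and the second bounds it from above. Hence, with positive probability, $|D(C)|\lesssim k^n\log^{d+1}k$ for all $C\in\K^\alpha$.
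\end{proof}

\end{document}
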